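\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bbm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbbm{1}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dd}{\,{\rm d}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[CLR type bounds for arbitrary critical potentials]{Two-sided Cwikel--Lieb--Rozenblum type bounds\\ for arbitrary critical potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V\ge0$ and $d\in\{2,3,4\}$. We prove that the number of negative eigenvalues of $-\Delta-V$ on $L^2(\R^d)$ is comparable, with constants depending only on $d$, to the maximal number of disjoint annuli on which the same operator has a negative Dirichlet eigenvalue. Nothing is lost in the coupling constant, so critical singularities of any shape are allowed. The statement is false for $d\ge5$. In three dimensions we also obtain a two-sided Lieb--Thirring bound, a Hardy--Lieb--Thirring inequality that holds uniformly over all attractive background potentials, and a diamagnetic inequality for the number of eigenvalues.
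\end{abstract}

\maketitle

\section{Introduction and Main Results}

For $d\ge3$ and $V\ge0$, the Cwikel--Lieb--Rozenblum (CLR) inequality \cite{Cw,Li,Ro} bounds the number of negative eigenvalues of a Schr\"odinger operator by
\begin{equation}\label{eq:CLR}
N(0,-\Delta-V)\lesssim_d\int_{\R^d}V(x)^{d/2}\dd x .
\end{equation}
Here $\lesssim_d$ indicates a constant depending only on $d$. Fefferman and Phong \cite{Fe} and Kerman and Sawyer \cite{KS} replaced the integral by a count of dyadic cubes and obtained estimates in both directions. Their upper and lower bounds match only after $V$ has been multiplied by a constant.

This loss is fatal for critical potentials. The basic example is
\begin{equation}\label{eq:Hardy}
V(x)=\frac{(d-2)^2}{4|x|^2}+W(x),\qquad W\ge0 ,
\end{equation}
for which $-\Delta-\lambda V$ has infinitely many negative eigenvalues whenever $\lambda>1$. Nevertheless, Ekholm and Frank \cite{EF} proved the Hardy--Lieb--Thirring inequality
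\begin{equation}\label{eq:HLT}
\Tr(-\Delta-V)_-^\gamma\lesssim_{\gamma,d}\int_{\R^d}W^{\gamma+d/2}\dd x,\qquad\gamma>0,
\end{equation}
which was extended to the fractional Laplacian in \cite{FLS1}. Duong, Frank, Le, Nam and Nguyen \cite{DFLNN} treated the endpoint $\gamma=0$ and showed that
\begin{equation}\label{eq:DFLNN}
N(0,-\Delta-V)\le1+C_d\int_{\R^d}W^{d/2}(1+|\ln|x||)^{d-1}\dd x .
\end{equation}
These results rely on the explicit form of the Hardy potential, and they are upper bounds only. The equivalence of Sobolev and CLR inequalities \cite{FLS2} applies to other backgrounds, but it requires a Sobolev inequality for the background operator and is tied to weighted $L^p$ norms.

In this paper we determine the number of bound states, up to a constant factor, for every attractive potential and at the exact value of the coupling constant. In one dimension the answer is Sturm's oscillation theorem: one counts disjoint intervals that carry a negative Dirichlet eigenvalue. We show that this principle survives, with annuli in place of intervals, precisely up to dimension four.

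By a \emph{potential} we mean a nonnegative Radon measure $V$ on $\R^d$ that is an increasing limit of compactly supported measures $V_n$ with $V_n(B(x,r))\le C_nr^{d-1}$ for all balls. This includes all nonnegative locally integrable functions, and all such densities on a hyperplane. We put
$$
h_V[u]=\int_{\R^d}|\nabla u|^2\dd x-\int_{\R^d}|u|^2\dd V .
$$
For $E\ge0$, let $N(-E,-\Delta-V)$ be the supremum of the dimensions of the subspaces of $C_c^\infty(\R^d)$ on which $h_V[u]+E\|u\|_2^2$ is negative definite. When $h_V$ is bounded below and closable, this is the number of eigenvalues below $-E$.

An open set $\Omega$ \emph{binds at level} $E$ if $h_V[u]+E\|u\|_2^2<0$ for some $u\in C_c^\infty(\Omega)$. An \emph{annulus} is a set
$$
A(a;r,R)=\{x:r<|x-a|<R\},\qquad 0<2r\le R<\infty,
$$
or a ball $A(a;0,R)=B(a,R)$. Let $P(E,V)$ be the maximal number of pairwise disjoint annuli that bind at level $E$. This quantity involves ground states only.

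\begin{theorem}[Counting bound states by annuli]\label{thm:main}
Let $d\in\{2,3,4\}$. There is a constant $C_d$ such that for every potential $V$ and every $E\ge0$,
$$
P(E,V)\le N(-E,-\Delta-V)\le C_d\,P(E/2,V).
$$
In particular,
\begin{equation}\label{eq:main}
P(0,V)\le N(0,-\Delta-V)\le C_d\,P(0,V).
\end{equation}
\end{theorem}

\begin{remark}
Let $\lambda_k$ be the min-max values of $\int|\nabla u|^2\dd x/\int|u|^2\dd V$. Let $\Lambda_k$ be the infimum, over families of $k$ disjoint annuli, of the largest of their first Dirichlet eigenvalues for this quotient. Taking $C_d$ to be an integer, \eqref{eq:main} gives
$$
\lambda_k\le\Lambda_k\le\lambda_{C_dk}.
$$
There is no constant in front of $\lambda_{C_dk}$. In contrast, the decompositions into annuli of Korevaar \cite{Ko} and Grigor'yan--Netrusov--Yau \cite{GNY}, and the higher order Cheeger inequalities of \cite{LOT}, all lose a factor in the eigenvalue.
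\end{remark}

\begin{remark}[From one bound state to many]
Let $\nu$ be a measure, and suppose that in every family of disjoint annuli binding at level $0$, at most $m$ members have $\nu(A)<1$. Then \eqref{eq:main} gives $N(0,-\Delta-V)\lesssim_d m+\nu(\R^d)$. The criterion for a single bound state may be of any kind, and the background may have bound states of its own.

As an example, take \eqref{eq:Hardy} with $d=3,4$, and let $\nu$ have density $CW^{d/2}(1+|\ln|x||)^{d-1}$ with $C$ large. A binding annulus inside the unit ball has $\nu(A)\ge1$, by H\"older's inequality and the Hardy--Sobolev inequality of Filippas and Tertikas \cite{FT}. The same holds outside the unit ball by inversion, and for small annuli that meet the unit sphere by Sobolev's inequality. The remaining annuli each contain a ball of fixed radius near the unit sphere, so only boundedly many of them are disjoint. This recovers \eqref{eq:DFLNN} for $d=3,4$, with a constant in place of $1$.
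\end{remark}

Since measures are allowed, the case $d=4$ also covers the relativistic operator in $\R^3$, for which the Coulomb potential is critical.

\begin{corollary}[Relativistic case]\label{cor:rel}
Let $n\in\{1,2,3\}$ and $0\le V\in L^1_{\rm loc}(\R^n)$. Then $N(0,\sqrt{-\Delta}-V)$ is comparable to $P(0,2V\otimes\delta_0)$, computed in $\R^{n+1}$. In particular, it is at most $C_{n+1}$ times the maximal number of functions $v\in C_c^\infty(\R^n)$ with pairwise disjoint supports and $\langle v,(\sqrt{-\Delta}-V)v\rangle<0$.
\end{corollary}

The proof of Theorem \ref{thm:main} has two parts. A greedy selection gives a set of about $P$ points such that no annulus staying away from these points binds. We then localize with a partition of unity that varies only on about $P$ Whitney balls. The usual IMS error is a potential, and at critical coupling it is not clear how to absorb it. We localize the Green function $G$ instead, in the spirit of the formula of Loss used in \cite{LY}. The error then has a kernel of size $|x-y|^2G(x,y)$, which is bounded near the diagonal exactly when $d\le4$. It is absorbed pointwise by a smooth part of $G$, and this smooth part is removed by finitely many linear conditions.

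In three dimensions more is true. For $0\le V\in L^1_{\rm loc}(\R^d)$ define the local length scale
$$
\ell_V(x)=\sup\{r>0:\ B(x,r)\text{ does not bind at level }r^{-2}\},
$$
with $\sup\emptyset=0$, and write $\Tr(-\Delta-V)_-^\gamma=\gamma\int_0^\infty N(-E,-\Delta-V)E^{\gamma-1}\dd E$.

\begin{theorem}[Two-sided Lieb--Thirring bound]\label{thm:LT}
For $\gamma>0$ and $0\le V\in L^1_{\rm loc}(\R^3)$,
$$
\int_{\R^3}\ell_V(x)^{-2\gamma-3}\dd x\ \lesssim_\gamma\ \Tr(-\Delta-V)_-^\gamma\ \lesssim_\gamma\ \int_{\R^3}\ell_V(x)^{-2\gamma-3}\dd x .
$$
\end{theorem}

Two-sided Lieb--Thirring bounds in terms of the landscape function were obtained in \cite{BFS} for potentials in the Kato class, which does not contain \eqref{eq:Hardy}. Our next result shows that for $\gamma>3/2$ the Hardy potential plays no special role in \eqref{eq:HLT}.

\begin{theorem}[Universal Hardy--Lieb--Thirring inequality]\label{thm:HLT}
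For $\gamma>3/2$ and all $0\le U,W\in L^1_{\rm loc}(\R^3)$,
$$
\Tr(-\Delta-U-W)_-^\gamma\lesssim_\gamma\Tr(-\Delta-U)_-^\gamma+\int_{\R^3}W^{\gamma+3/2}\dd x .
$$
In particular, if $-\Delta-U\ge0$, then the Lieb--Thirring inequality holds for $-\Delta-U-W$ with a constant independent of $U$.
\end{theorem}

For comparison, the result of \cite{FSW} for general backgrounds assumes a ground state that is bounded above and below, and its constant depends on these bounds.

A magnetic field can lower excited eigenvalues \cite{AHS}. Bounds such as \eqref{eq:CLR} are known to persist in a magnetic field \cite{Ro2,Fr}. We can compare the counting functions themselves, with the magnetic one defined through $C_c^\infty$ as above.

\begin{theorem}[Diamagnetic inequality for the number of eigenvalues]\label{thm:mag}
There is a universal constant $C$ such that for all $\mathbf A\in L^2_{\rm loc}(\R^3;\R^3)$, $0\le V\in L^1_{\rm loc}(\R^3)$ and $E\ge0$,
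$$
N(-E,(-i\nabla+\mathbf A)^2-V)\le C\,N(-E/2,-\Delta-V).
$$
\end{theorem}

The restrictions on $d$ and $\gamma$ in Theorems \ref{thm:main}, \ref{thm:LT} and \ref{thm:HLT} are necessary.

\begin{proposition}[Optimality]\label{prop:sharp}
{\rm(a)} For $d\ge5$ there are bounded, compactly supported $V_n\ge0$ with $N(0,-\Delta-V_n)\ge n$ and $P(0,V_n)\lesssim_d1$.

{\rm(b)} For $d\ge4$, the analogues of Theorems \ref{thm:LT} and \ref{thm:HLT}, with exponents $-2\gamma-d$ and $\gamma+d/2$, fail for every $\gamma>0$.

{\rm(c)} Theorem \ref{thm:HLT} fails for $0<\gamma\le3/2$.
\end{proposition}

We do not know whether \eqref{eq:main} holds for $d\ge5$ when annuli are replaced by arbitrary open sets, and we make no attempt to optimize constants.

Section \ref{sec:main} contains the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:rel}. Theorems \ref{thm:LT}--\ref{thm:mag} are proved in Section \ref{sec:three}, and Proposition \ref{prop:sharp} in Section \ref{sec:sharp}.

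\section{Counting by Annuli}\label{sec:main}

In this section $d\in\{2,3,4\}$, test functions are real-valued, and constants depend only on $d$ unless indicated otherwise. Test functions with disjoint supports do not interact, which proves the lower bound in Theorem \ref{thm:main}.

If $V_n\uparrow V$, then $N(-E,-\Delta-V_n)\uparrow N(-E,-\Delta-V)$ and $P(E/2,V_n)\le P(E/2,V)$. For the upper bound we may therefore assume that $V$ has compact support and $V(B(x,r))\le C_Vr^{d-1}$. Maz'ya's trace inequality \cite[Section 1.4]{Ma}, applied to $u^2$, then gives
\begin{equation}\label{eq:trace}
\int u^2\dd V\lesssim_V\|u\|_2\|\nabla u\|_2 .
\end{equation}
By Poincar\'e's inequality, sets of sufficiently small diameter do not bind. We fix $E\ge0$ and write $P=P(E/2,V)$. If $P=0$, then no ball binds and there is nothing to prove. So we assume $1\le P<\infty$.

\subsection{A Piercing Set}

\begin{lemma}\label{lem:pierce}
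There is a nonempty finite set $Z\subset\R^d$ with $\#Z\lesssim P$ such that an annulus $A(a;r,R)$ does not bind at level $E/2$ whenever $A(a;r,2R)\cap Z=\emptyset$.
\end{lemma}

\begin{proof}
Start with $Z=\emptyset$. At step $i$, consider all annuli $A(a;r,R)$ that bind at level $E/2$ and for which $A(a;r,2R)$ contains no point of the current set $Z$. If there are none, stop. Otherwise their outer radii have a positive infimum, and we select one of them, $A(a_i;r_i,R_i)$, with $R_i$ at most twice this infimum. We add to $Z$ a set of boundedly many points that meets every ball of radius $R_i/8$ contained in $B(a_i,2R_i)$.

Let $A(a;r,R)$ be selected at a later step, so that $R\ge R_i/2$. We claim that it is disjoint from $B(a_i,R_i)$. Suppose that $y$ lies in both sets, and let $y'$ be obtained by moving $y$ radially away from $a$ by the distance $R_i/4$. Then $B(y',R_i/8)\subset B(a_i,2R_i)$. The points of this ball are at distance more than $r$ and less than $R+3R_i/8<2R$ from $a$. Hence $A(a;r,2R)$ contains a point added at step $i$, a contradiction.

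The selected annuli are thus pairwise disjoint, and the procedure stops after at most $P$ steps.
\end{proof}

\subsection{Localization}

Let $\delta(x)=\dist(x,Z)$ and $B_x=B(x,\delta(x)/100)$, and let $tB_x$ denote the concentric dilate. We use the standard Whitney covering. Choose a maximal set $X\subset\R^d\setminus Z$ for which the balls $\frac15B_x$, $x\in X$, are disjoint. Since $\delta$ is $1$-Lipschitz, the balls $B_x$ cover $\R^d\setminus Z$ and the balls $10B_x$ have bounded overlap. There are $0\le\theta_x\in C_c^\infty(2B_x)$ with
\begin{equation}\label{eq:whitney}
\sum_{x\in X}\theta_x^2=1,\qquad\sum_{x\in X}|\nabla\theta_x|^2\lesssim\delta^{-2}\qquad\text{on }\R^d\setminus Z .
\end{equation}
The next lemma merges all but about $P$ of these balls into one set that does not bind.

\begin{lemma}\label{lem:partition}
There is a set $X_0\subset X$ with $\#X_0\lesssim P$ and $E\delta(x)^2\lesssim1$ for $x\in X_0$, with the following property. Let $K=\bigcup_{x\in X_0}\overline{3B_x}$. There are functions $\chi_j:\R^d\setminus Z\to[0,1]$ and open sets $\Omega_j$, indexed by $j\in X_0\cup\{*\}$, such that:
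\begin{enumerate}
\item[(a)] $\sum_j\chi_j^2=1$, and $\sum_j|\chi_j(y)-\chi_j(y')|^2\lesssim|y-y'|^2/\delta(y)^2$ for $|y-y'|\le\delta(y)/2$;
\item[(b)] $\chi_*=1$ outside the interior of $K$;
\item[(c)] $B(y,\delta(y)/100)\subset\Omega_j$ whenever $\chi_j(y)\ne0$;
\item[(d)] no $\Omega_j$ binds at level $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in X$ put $Z_x=Z\cap B(x,100\delta(x))$, and call $x$ \emph{thin} if $\diam Z_x\le\delta(x)/100$. Let $L\ge2$ be a large constant. Call $x$ \emph{near} if it is thin and $\delta(x)\sqrt E<1$, and \emph{far} if $\delta(x)\sqrt E\ge L$. Let $X_0$ consist of the points that are neither near nor far. Define
$$
\chi_x=\theta_x,\quad\Omega_x=4B_x\quad(x\in X_0),\qquad
\chi_*=\Big(\sum_{x\notin X_0}\theta_x^2\Big)^{1/2},\quad\Omega_*=\bigcup_{x\notin X_0}4B_x .
$$
Properties (a), (b) and (c) follow from \eqref{eq:whitney} and $\theta_x\in C_c^\infty(2B_x)$.

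\emph{The size of $X_0$.} Each $x\in X$ with $1\le\delta(x)\sqrt E<L$ lies within distance $LE^{-1/2}$ of $Z$. Comparing volumes, there are $\lesssim_L\#Z$ such points.

It remains to count the points that are not thin. We use the farthest-point ordering of $Z$: choose $z_1$ arbitrarily, and then $z_k$ to maximize $\varrho_k=\dist(z_k,\{z_1,\dots,z_{k-1}\})$, with $\varrho_1=\infty$. The numbers $\varrho_k$ are nonincreasing. Hence, for every $t>0$, each point of $Z$ is within distance $t$ of some $z_k$ with $\varrho_k>t$.

Let $x$ be not thin and take $t=\delta(x)/300$. Two points of $Z_x$ are more than $3t$ apart. So there are $i<k$ with $z_i,z_k\in B(x,101\delta(x))$ and $\varrho_k>t$. Since $\varrho_k\le|z_i-z_k|$, we get
$$
\varrho_k/202\le\delta(x)\le300\varrho_k,\qquad|x-z_k|\le101\delta(x).
$$
For each $k$, only boundedly many $x\in X$ satisfy these conditions. Thus $\#X_0\lesssim_L\#Z\lesssim P$.

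\emph{Proof of {\rm(d)}.} The balls $4B_x$ do not bind, by Lemma \ref{lem:pierce}. For $\Omega_*$ it suffices to treat each connected component. If $4B_x$ meets $4B_{x'}$, then
\begin{equation}\label{eq:neighbors}
\tfrac{12}{13}\delta(x)\le\delta(x')\le\tfrac{13}{12}\delta(x),\qquad|x-x'|\le\tfrac1{12}\delta(x).
\end{equation}
So a component consists either of near balls only or of far balls only.

For thin $x$, all points of $Z_x$ are within distance $1.01\delta(x)$ of $x$. By \eqref{eq:neighbors}, the set $Z_x$ is therefore the same set $Z'$ for all balls of a near component. Fix $a\in Z'$, and put $r=\diam Z'$ and $R=\frac12\dist(a,Z\setminus Z')\in(0,\infty]$. For each ball $4B_x$ of the component we have $r\le\delta(x)/100$ and $R\ge49\delta(x)$, while $0.96\delta(x)<|y-a|<1.05\delta(x)$ for $y\in4B_x$. Hence the component lies in $\{r<|y-a|<R\}$, and $\{r<|y-a|<2R\}$ contains no point of $Z$. Every test function on the component is thus supported in an annulus to which Lemma \ref{lem:pierce} applies.

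Far components occur only if $E>0$, and they lie in $\{\delta>\frac12LE^{-1/2}\}$. Take a partition of unity $\sum_k\xi_k^2=1$ with $\xi_k$ supported in balls of radius $\frac1{10}LE^{-1/2}$ and $\sum_k|\nabla\xi_k|^2\lesssim E/L^2$. Fix $L$ so that this sum is at most $E/2$. By Lemma \ref{lem:pierce}, those balls that meet a far component do not bind at level $E/2$. For $u$ supported in such a component, the IMS formula gives
$$
h_V[u]+E\|u\|_2^2\ge\sum_k\Big(h_V[\xi_ku]+\frac E2\|\xi_ku\|_2^2\Big)\ge0 .\qedhere
$$
\end{proof}

\subsection{Green Functions}

Let $D$ be a ball containing the support of $V$ and all $5B_x$, $x\in X_0$. No constant below depends on $D$. We replace $\Omega_*$ by $\Omega_*\cap D$, and put $\cN=D\setminus(K\cup Z)$. By (b) and (c), $\cN\subset\Omega_*$. Since points have zero capacity, $H^1_0(\cN)=H^1_0(D\setminus K)$.

Write $t[v]=\|\nabla v\|_2^2+E\|v\|_2^2$. For open $\Omega\subset D$, let $G_\Omega$ be the Dirichlet Green function of $-\Delta+E$, extended by zero. For a signed measure $f$ such that $|f|$ has finite energy, we have
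$$
\cG_\Omega[f]:=\sup_{0\ne v\in H^1_0(\Omega)}\frac{\langle f,v\rangle^2}{t[v]}=\iint G_\Omega(y,y')\dd f(y)\dd f(y') ;
$$
see \cite[Chapter 2]{FOT} for the standard facts about such measures. By \eqref{eq:trace}, the measure $bV$ has finite energy for every bounded Borel function $b$. The Schwarz inequality and (d) give
\begin{equation}\label{eq:BS}
\cG_{\Omega_j}[bV]\le\int b^2\dd V .
\end{equation}

We split $\cG_\Omega$ in two steps: we first sweep the charge out of $\cN$, and then smear it locally.

\medskip\noindent\emph{Sweeping.} Let $\Pi$ be the $t$-orthogonal projection of $H^1_0(D)$ onto $H^1_0(\cN)$, and define the balayage $Sf$ by $\langle Sf,v\rangle=\langle f,(1-\Pi)v\rangle$. By the maximum principle, $1-\Pi$ preserves positivity. Hence $Sf$ is a measure of finite energy supported in $K$, and $|Sf|\le S|f|$. The orthogonal decomposition of $H^1_0(\Omega)$ gives
\begin{equation}\label{eq:sweep}
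\cG_\Omega[f]=\cG_\cN[f]+\cG_\Omega[Sf]\qquad\text{if }\cN\subset\Omega\subset D .
\end{equation}
If $f$ is carried by $K$, then $Sf=f$. If $f$ is carried by $\cN$, then $Sf$ is supported in $\partial K$, because $\Pi v=0$ for $v$ supported in the interior of $K$. On $\cN\cup\partial K$ we have $\chi_*=1$ and $\chi_x=0$ for $x\in X_0$. Therefore, for $f$ supported in $D$,
\begin{equation}\label{eq:commute}
S(\chi_*f)=\chi_*Sf,\qquad\chi_xf=\chi_xSf\quad(x\in X_0).
\end{equation}

\medskip\noindent\emph{Smearing.} Let $\sigma=\epsilon\delta$, where $\epsilon\le10^{-4}$ is so small that $E\sigma^2\le1$ on $K$. For $y\in K$, let $\nu_y$ be the multiple of Lebesgue measure on $B(y,\sigma(y))$ for which $\int v\dd\nu_y=v(y)$ whenever $(-\Delta+E)v=0$ near the closed ball. Its total mass lies in $[c,1]$, with $c>0$ independent of $\epsilon$. For nonnegative supersolutions we have $\int v\dd\nu_y\le v(y)$. For $y,y'\in K$ define
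\begin{equation}\label{eq:g}
g(y,y')=G_D(y,y')-\iint G_D\dd\nu_y\dd\nu_{y'}\ge0,
\end{equation}
and
$$
m(y,y')=\sigma(y)^{2-d}\,\1(|y-y'|\le3\sigma(y)).
$$
The following lemma is the only place where $d\le4$ is used.

\begin{lemma}\label{lem:kernel}
If $\epsilon$ is small enough, then there is $c>0$ such that for all $y\ne y'$ in $K$,
\begin{equation}\label{eq:kernel}
\sum_j\chi_j(y)\chi_j(y')G_{\Omega_j}(y,y')\ge g(y,y')+c\,m(y,y').
\end{equation}
\end{lemma}

\begin{proof}
The constants in this proof do not depend on $\epsilon$. For open $\Omega\subset D$, the difference $G_D-G_\Omega$ solves $(-\Delta+E)v=0$ in $\Omega$ in each variable. Hence $D$ can be replaced in \eqref{eq:g} by any $\Omega$ that contains the supports of $\nu_y$ and $\nu_{y'}$.

If $|y-y'|>3\sigma(y)$, then these supports are disjoint and $g(y,y')=0$. In this case \eqref{eq:kernel} is trivial.

Now let $|y-y'|\le3\sigma$, where $\sigma=\sigma(y)$. Both supports lie in $B(y,5\sigma)$. With $B=B(y,20\sigma)$ we have $g(y,y')\le G_B(y,y')$. This is $\lesssim|y-y'|^{2-d}$ for $d=3,4$, and $\lesssim\ln(20\sigma/|y-y'|)$ for $d=2$. Since $d\le4$, it follows that
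\begin{equation}\label{eq:dim}
|y-y'|^2g(y,y')\lesssim\sigma^{4-d}.
\end{equation}

If $\chi_j(y)\ne0$, then $B\subset\Omega_j$ by (c). Since $E\sigma^2\le1$, we have $G_{\Omega_j}\ge G_B\gtrsim\sigma^{2-d}$ on $B(y,5\sigma)\times B(y,5\sigma)$. Thus
$$
G_{\Omega_j}(y,y')=g(y,y')+\iint G_{\Omega_j}\dd\nu_y\dd\nu_{y'}\ge g(y,y')+c_1\sigma^{2-d}.
$$
By (a),
$$
\Theta:=1-\sum_j\chi_j(y)\chi_j(y')=\frac12\sum_j|\chi_j(y)-\chi_j(y')|^2\lesssim\frac{\epsilon^2|y-y'|^2}{\sigma^2}.
$$
Together with \eqref{eq:dim}, this shows that the left side of \eqref{eq:kernel} is at least
$$
(1-\Theta)\big(g(y,y')+c_1\sigma^{2-d}\big)\ge g(y,y')+(c_1-C\epsilon^2)\sigma^{2-d}.
$$
It remains to choose $\epsilon$ with $C\epsilon^2\le c_1/2$.
\end{proof}

From now on $\epsilon$ is fixed, depending only on $d$.

\subsection{Conclusion of Theorem \ref{thm:main}}

Let $\cM\subset C_c^\infty(\R^d)$ be a finite-dimensional space on which $t[u]<\int u^2\dd V$ for $u\ne0$. We choose $D$ so that it also contains the supports of all $u\in\cM$. For $u\in\cM$ put
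$$
f=uV,\qquad F=S|f|,\qquad\mathfrak m=\iint m\dd F\dd F .
$$
The measure $F$ has no atoms, so the diagonal does not contribute to these integrals. We apply successively \eqref{eq:BS}, then \eqref{eq:sweep} with \eqref{eq:commute}, and then Lemma \ref{lem:kernel}:
\begin{equation}\label{eq:lower}
\begin{aligned}
\int u^2\dd V=\sum_j\int\chi_j^2u^2\dd V&\ge\sum_j\cG_{\Omega_j}[\chi_j|f|]\\
&=\cG_\cN[|f|]+\sum_j\cG_{\Omega_j}[\chi_jF]\\
&\ge\cG_\cN[|f|]+\iint g\dd F\dd F+c\,\mathfrak m .
\end{aligned}
\end{equation}

On the other hand, let $w$ be the density of the measure $\int\nu_y\dd(Sf)(y)$. It depends linearly on $u$. The kernels $G_\cN$ and $g$ are nonnegative and $|Sf|\le F$. So \eqref{eq:sweep} and \eqref{eq:g} give
\begin{equation}\label{eq:upper}
\cG_D[f]\le\cG_\cN[|f|]+\iint g\dd F\dd F+\cG_D[w].
\end{equation}
The function $w$ is supported in $\bigcup_{x\in X_0}4B_x$ and satisfies
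$$
|w(z)|\lesssim\int\sigma(y)^{-d}\,\1(|z-y|<\sigma(y))\dd F(y).
$$
Squaring and integrating, we obtain $\|\sigma w\|_2^2\lesssim\mathfrak m$.

Let $0<\eta<1$. For each $x\in X_0$, take the dyadic cubes that meet $4B_x$ and have side length in $(\eta\sigma(x)/4,\eta\sigma(x)/2]$. Keep the maximal ones among all these cubes. This gives $\lesssim\eta^{-d}\#X_0$ disjoint cubes $Q\subset D$ that cover the support of $w$, and the side of each $Q$ is at most $\eta\inf_Q\sigma$.

Suppose that $\int_Qw=0$ for all of them. Write $v_Q$ for the mean of $v$ over $Q$. Poincar\'e's inequality gives, for $v\in H^1_0(D)$,
$$
\Big|\int wv\Big|=\Big|\sum_Q\int_Qw\,(v-v_Q)\Big|\lesssim\eta\|\sigma w\|_2\|\nabla v\|_2 .
$$
Thus $\cG_D[w]\lesssim\eta^2\mathfrak m$. We fix $\eta$, depending only on $d$, so that $\cG_D[w]\le c\,\mathfrak m$. Then \eqref{eq:lower} and \eqref{eq:upper} imply $\cG_D[f]\le\int u^2\dd V$, and therefore
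$$
\Big(\int u^2\dd V\Big)^2=\langle f,u\rangle^2\le\cG_D[f]\,t[u]\le t[u]\int u^2\dd V .
$$
So $\int u^2\dd V\le t[u]$, which forces $u=0$. Consequently $\dim\cM$ does not exceed the number of cubes, which is $\lesssim\#X_0\lesssim P$. This proves Theorem \ref{thm:main}.\qed

\begin{proof}[Proof of Corollary \ref{cor:rel}]
For $v\in C_c^\infty(\R^n)$ we have
$$
2\langle v,\sqrt{-\Delta}\,v\rangle=\inf\Big\{\int_{\R^{n+1}}|\nabla u|^2:\ u\in C_c^\infty(\R^{n+1}),\ u(\cdot,0)=v\Big\}.
$$
The infimum is approached by approximating the harmonic extension of $v$ in the energy norm. Doing this for a basis, we can lift every finite-dimensional negative subspace for $\sqrt{-\Delta}-V$ to one for $-\Delta-2V\otimes\delta_0$. Conversely, restriction to the hyperplane maps negative subspaces injectively to negative subspaces. Hence
$$
N(0,\sqrt{-\Delta}-V)=N(0,-\Delta-2V\otimes\delta_0),
$$
and Theorem \ref{thm:main} applies. The restrictions of test functions for disjoint binding annuli have disjoint supports and negative energy.
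\end{proof}

\section{Three-Dimensional Case}\label{sec:three}

\subsection{Weighted Poincar\'e Inequality}

For $V\ge0$, ground states are supersolutions of an equation that does not involve $V$. In three dimensions the weak Harnack inequality then controls their $L^q$ norms for some $q>2$. This gives the following lemma. Inequalities of this type are classical for Muckenhoupt weights \cite{FKS}. Frank and Seiringer \cite{FS} used one, with a Coulomb weight, to prove a Lieb--Thirring inequality for point interactions.

\begin{lemma}\label{lem:poincare}
Let $Q\subset\R^3$ be a cube of side $s$, and let $0\le E\le s^{-2}$. Let $\phi>0$ be a $C^1$ function with $(-\Delta+E)\phi\ge0$ in the concentric ball of radius $10s$. Then for $2\le q<3$ and $v\in H^1(Q)$,
$$
\|\phi(v-v_Q)\|_{L^q(Q)}\lesssim_qs^{3/q-1/2}\|\phi\nabla v\|_{L^2(Q)} .
$$
\end{lemma}

\begin{proof}
By density we may assume that $v$ is Lipschitz. Divide $Q$ into $8^n$ cubes $Q'$ of side $s_n=2^{-n}s$, and let $v_n$ be equal to $v_{Q'}$ on each $Q'$. The weak Harnack inequality \cite[Theorem 8.18]{GT} gives
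\begin{equation}\label{eq:harnack}
\|\phi\|_{L^q(Q')}\lesssim_qs_n^{3/q}\inf_{Q'}\phi\qquad(q<3).
\end{equation}
By Poincar\'e's inequality, $|v_{n+1}-v_n|\lesssim s_n^{-1/2}\|\nabla v\|_{L^2(Q')}$ on $Q'$. Since $q\ge2$,
$$
\|\phi(v_{n+1}-v_n)\|_{L^q(Q)}^q\lesssim_qs_n^{3-q/2}\sum_{Q'}\|\phi\nabla v\|_{L^2(Q')}^q\le s_n^{3-q/2}\|\phi\nabla v\|_{L^2(Q)}^q .
$$
Now take $q$-th roots and sum over $n\ge0$.
\end{proof}

We apply the lemma as follows. Let $V\ge0$ be bounded, and let $\Omega$ be a bounded open set that does not bind at level $E$. On each component of $\Omega$, let $\phi>0$ be the Dirichlet ground state of $-\Delta-V$, with eigenvalue $\lambda\ge-E$. Then $\phi\in C^1(\Omega)$ and
$$
(-\Delta+E)\phi=(V+\lambda+E)\phi\ge0 .
$$
For smooth $\mathbf A$ and Lipschitz $u=\phi v$ with compact support in $\Omega$, the ground state representation gives
\begin{equation}\label{eq:gsr}
\int\Big(|(-i\nabla+\mathbf A)u|^2+(E-V)|u|^2\Big)\dd x\ge\int\phi^2|(-i\nabla+\mathbf A)v|^2\dd x .
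\end{equation}
Except in Section \ref{sec:mag}, we use this with $\mathbf A=0$.

\subsection{Conclusion of Theorem \ref{thm:LT}}

Write $\ell=\ell_V$. If $\ell(x)<r$, then $B(x,r)$ binds at level $r^{-2}$. A maximal $2r$-separated subset of $\{\ell<r\}$ gives disjoint balls of this kind. Hence
$$
|\{\ell<r\}|\lesssim r^3N(-r^{-2},-\Delta-V).
$$
Multiplying by $r^{-2\gamma-4}$ and integrating over $r>0$ proves the lower bound.

For the upper bound we may assume that $V$ is bounded, since truncating $V$ can only increase $\ell$. Then $\ell>0$. If $\ell(x)=\infty$ for some $x$, then $h_V\ge0$ and there is nothing to prove. Otherwise $\ell$ is finite and $1$-Lipschitz, and $B(x,\ell(x))$ does not bind at level $\ell(x)^{-2}$.

Take the Whitney covering \eqref{eq:whitney} of $\R^3$ with $\ell$ in place of $\delta$. The IMS formula gives
\begin{equation}\label{eq:IMS}
h_V[u]+E\|u\|_2^2\ge\sum_{x\in X}\Big(h_V[\theta_xu]+\big(E-C_1\ell(x)^{-2}\big)\|\theta_xu\|_2^2\Big).
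\end{equation}
The terms with $E\ge(C_1+1)\ell(x)^{-2}$ are nonnegative.

For each of the other terms, let $\phi$ be the ground state on $B(x,\ell(x))$. Cover $2B_x$ by $\lesssim\eta^{-3}$ disjoint cubes of side $\eta\ell(x)$, and require that $\theta_xu/\phi$ have mean zero on each of them. For small $\eta$, Lemma \ref{lem:poincare} with $q=2$ and \eqref{eq:gsr} yield
$$
\|\theta_xu\|_2^2\lesssim\eta^2\ell(x)^2\big(h_V[\theta_xu]+\ell(x)^{-2}\|\theta_xu\|_2^2\big).
$$
If $\eta$ is a sufficiently small universal constant, then this term of \eqref{eq:IMS} is nonnegative as well. Therefore
$$
N(-E,-\Delta-V)\lesssim\#\{x\in X:(C_1+1)\ell(x)^{-2}>E\}.
$$
Integrating over $E$, we find
$$
\Tr(-\Delta-V)_-^\gamma\lesssim_\gamma\sum_{x\in X}\ell(x)^{-2\gamma}\lesssim_\gamma\int_{\R^3}\ell^{-2\gamma-3}\dd x .\qed
$$

\subsection{Conclusion of Theorem \ref{thm:HLT}}

By monotone convergence we may assume that $U$ and $W$ are bounded. Fix $3<p<\gamma+3/2$, and put $q=2p/(p-1)\in(2,3)$. Let $M$ be the Hardy--Littlewood maximal operator. We claim that
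\begin{equation}\label{eq:pointwise}
\ell_{U+W}^{-2}\lesssim_p\ell_U^{-2}+\big(M(W^p)\big)^{1/p}.
\end{equation}

Suppose that $r<\ell_U(x)$ and $r^2(M(W^p)(x))^{1/p}\le c_p$, with a small constant $c_p$. To prove \eqref{eq:pointwise} it suffices to show that $\ell_{U+W}(x)\ge r/50$. By scaling we may take $r=1$.

Let $\phi$ be the ground state of $-\Delta-U$ on $B(x,1)$, and let $Q$ be the cube with center $x$ and side $1/25$. For $u=\phi v\in C_c^\infty(B(x,1/50))$, the function $v$ vanishes on $\partial Q$, so $|v_Q|\lesssim\|\nabla v\|_2$. By Lemma \ref{lem:poincare}, \eqref{eq:harnack} and \eqref{eq:gsr},
$$
\|u\|_q^2\lesssim_p\|\phi\nabla v\|_2^2\le h_U[u]+\|u\|_2^2 .
$$
If $c_p$ is small enough, H\"older's inequality gives
$$
\int W|u|^2\dd x\le\|W\|_{L^p(B(x,1))}\|u\|_q^2\le h_U[u]+\|u\|_2^2 .
$$
Thus $h_{U+W}[u]\ge-\|u\|_2^2$, and $\ell_{U+W}(x)\ge1/50$. This proves \eqref{eq:pointwise}.

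Now raise \eqref{eq:pointwise} to the power $\gamma+3/2$ and integrate. Since $\gamma+3/2>p$, the maximal theorem bounds the last term by a constant times $\int W^{\gamma+3/2}$. Applying Theorem \ref{thm:LT} to $U+W$ and to $U$ completes the proof.\qed

\subsection{Conclusion of Theorem \ref{thm:mag}}\label{sec:mag}

We prove the upper bound $CP$ with $P=P(E/2,V)$; this suffices by the lower bound in Theorem \ref{thm:main}. Negativity on a finite-dimensional space of test functions is stable under approximation. So we may assume that $\mathbf A$ is smooth and that $V$ is bounded with compact support. If $P=0$, the claim follows from the diamagnetic inequality.

Let $1\le P<\infty$, and apply Lemmas \ref{lem:pierce} and \ref{lem:partition} to the non-magnetic operator. Consider a finite-dimensional space of test functions on which the magnetic form is negative definite. Since points have zero capacity, we may assume that its elements vanish near $Z$. As before, we intersect $\Omega_*$ with a large ball $D$.

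By (a) and (b), $\sum_j|\nabla\chi_j|^2\le C_2\delta^{-2}\1_K$. Let $\phi_j$ be the ground state on the components of $\Omega_j$, and put $v_j=\chi_ju/\phi_j$. By the IMS formula and \eqref{eq:gsr}, the left side of \eqref{eq:gsr} is at least
\begin{equation}\label{eq:magIMS}
\sum_j\Big(\int\phi_j^2|(-i\nabla+\mathbf A)v_j|^2\dd x-C_2\int_K\delta^{-2}\phi_j^2|v_j|^2\dd x\Big).
\end{equation}
For each $j$, cover $\{y\in K:\chi_j(y)\ne0\}$ by disjoint dyadic cubes whose sides $s$ are comparable to a small fixed multiple of $\delta$. In total we need $\lesssim\#X_0\lesssim P$ cubes. If the multiple is small enough, then $C_2\delta^{-2}\le s^{-2}$ on each cube, and by (c) Lemma \ref{lem:poincare} applies to it with the weight $\phi_j$.

For such a cube $Q$, let $T_{\mathbf A}$ be the operator in $L^2(Q,\phi_j^2\dd x)$ given by the form $\int_Q\phi_j^2|(-i\nabla+\mathbf A)v|^2$ on $H^1(Q)$. Applying Lemma \ref{lem:poincare} to $8^n$ subcubes, we see that $T_0$ has at most $8^n$ eigenvalues below $c4^ns^{-2}$. Hence $\Tr e^{-s^2T_0}\lesssim1$.

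By the diamagnetic inequality, $e^{-\tau T_{\mathbf A}}$ is dominated pointwise by $e^{-\tau T_0}$; see \cite[Chapters 2 and 4]{Ou}. Comparing Hilbert--Schmidt norms gives $\Tr e^{-s^2T_{\mathbf A}}\lesssim1$. So $T_{\mathbf A}$ has boundedly many eigenvalues in $[0,s^{-2}]$.

If each $v_j$ is orthogonal to the corresponding eigenfunctions on each of its cubes, then \eqref{eq:magIMS} is nonnegative. These are $\lesssim P$ linear conditions on $u$, and the theorem follows.\qed

\section{Counterexamples}\label{sec:sharp}

All parts of Proposition \ref{prop:sharp} use the same construction. Let $k\ge3$ and $n\ge1$. Choose $n$ disjoint balls with centers $x_i$ in the unit ball $B$ of $\R^k$. In the $i$-th ball, choose a smooth compactly supported function $\zeta_i$ that equals $1$ near $x_i$. Put
$$
\phi=1+\sum_{i=1}^n\big(\epsilon^2+|x-x_i|^2\big)^{-(k-2)/2},\qquad U=-\frac{\Delta\phi}{\phi},\qquad u_i=\phi\zeta_i .
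$$
The function $\phi$ is superharmonic, so $U$ is nonnegative and bounded. Moreover $h_U[\phi v]=\int\phi^2|\nabla v|^2\ge0$. As $\epsilon\to0$, the energies $h_U[u_i]$ stay bounded, while $\|u_i\|_q\to\infty$ whenever $q(k-2)\ge k$. For $k\ge4$ we can therefore fix $\epsilon$ such that
\begin{equation}\label{eq:soft}
h_U[u_i]\le\|u_i\|_2^2,\qquad i=1,\dots,n .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
(a) Take $k=d-1\ge4$ and write $x=(x_1,x')\in\R\times\R^k$. Let $\mathcal B=(-1,1)\times B$ and
$$
V_n(x)=(U(x')+5)\1_{\mathcal B}(x).
$$
Choose $0\ne\zeta\in C_c^\infty(-1,1)$ with $\|\zeta'\|_2^2\le3\|\zeta\|_2^2$. By \eqref{eq:soft}, the $n$ functions $\zeta(x_1)u_i(x')$ have negative energy. Their supports are disjoint, so $N(0,-\Delta-V_n)\ge n$.

Since $h_U\ge0$, we also have
$$
h_{V_n}[u]\ge\int|\partial_1u|^2\dd x-5\int_{\mathcal B}|u|^2\dd x .
$$
If an annulus $A(a;r,R)$ binds, then the corresponding one-dimensional form is negative on some interval $I\subset A(a;r,R)$ parallel to the $x_1$-axis. Either $I\cap\mathcal B$ has length $2$, or the test function vanishes at one of its endpoints. In the second case, Poincar\'e's inequality shows that $I\cap\mathcal B$ has length at least $1/\sqrt5$. In both cases $R\ge1/5$, and so $R-r\ge1/10$.

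Thus the annulus contains a ball of radius $1/20$ whose center is within distance $1$ of $\mathcal B$. The number of disjoint balls of this kind is bounded in terms of $d$, which gives $P(0,V_n)\lesssim_d1$.

(b) Take $k=d\ge4$ and $W=2\cdot\1_B$. By \eqref{eq:soft}, $h_{U+W}[u_i]\le-\|u_i\|_2^2$, and so $\Tr(-\Delta-U-W)_-^\gamma\ge n$. On the other hand, $\Tr(-\Delta-U)_-^\gamma=0$, and $W$ does not depend on $n$. Moreover $h_U\ge0$ implies
$$
\ell_{U+W}(x)\ge\max\{2^{-1/2},|x|-1\},
$$
so $\int\ell_{U+W}^{-2\gamma-d}$ is bounded independently of $n$.

(c) Take $k=3$ and $n=1$. Put $p=\gamma+3/2\le3$, $q=2p/(p-1)\ge3$ and $W=(|u_1|/\|u_1\|_q)^{q-2}$. Then $\int W^p=1$, and
$$
h_{U+W}[u_1]=h_U[u_1]-\|u_1\|_q^2\to-\infty\qquad\text{as }\epsilon\to0 .
$$
Since $\|u_1\|_2$ stays bounded, the lowest eigenvalue of $-\Delta-U-W$ tends to $-\infty$, although $-\Delta-U\ge0$.
\end{proof}

\begin{thebibliography}{99}

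\bibitem{AHS} J. Avron, I. Herbst, B. Simon, Schr\"odinger operators with magnetic fields. I. General interactions, \emph{Duke Math. J.} 45 (1978).

\bibitem{BFS} S. Bachmann, R. Froese, S. Schraven, Two-sided Lieb--Thirring bounds, arXiv preprint (2024).

\bibitem{Cw} M. Cwikel, Weak type estimates for singular values and the number of bound states of Schr\"odinger operators, \emph{Ann. of Math.} 106 (1977).

\bibitem{DFLNN} G. K. Duong, R. L. Frank, T. M. T. Le, P. T. Nam, P.-T. Nguyen, Cwikel--Lieb--Rozenblum type inequalities for Hardy--Schr\"odinger operator, arXiv preprint (2023).

\bibitem{EF} T. Ekholm, R. L. Frank, On Lieb--Thirring inequalities for Schr\"odinger operators with virtual level, \emph{Comm. Math. Phys.} 264 (2006).

\bibitem{FKS} E. Fabes, C. Kenig, R. Serapioni, The local regularity of solutions of degenerate elliptic equations, \emph{Comm. Partial Differential Equations} 7 (1982).

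\bibitem{Fe} C. Fefferman, The uncertainty principle, \emph{Bull. Amer. Math. Soc.} 9 (1983).

\bibitem{FT} S. Filippas, A. Tertikas, Optimizing improved Hardy inequalities, \emph{J. Funct. Anal.} 192 (2002).

\bibitem{Fr} R. L. Frank, Remarks on eigenvalue estimates and semigroup domination, \emph{Contemp. Math.} 500 (2009).

\bibitem{FLS1} R. L. Frank, E. H. Lieb, R. Seiringer, Hardy--Lieb--Thirring inequalities for fractional Schr\"odinger operators, \emph{J. Amer. Math. Soc.} 21 (2008).

\bibitem{FLS2} R. L. Frank, E. H. Lieb, R. Seiringer, Equivalence of Sobolev inequalities and Lieb--Thirring inequalities, in \emph{XVIth International Congress on Mathematical Physics}, World Scientific, 2010.

\bibitem{FS} R. L. Frank, R. Seiringer, Lieb--Thirring inequality for a model of particles with point interactions, \emph{J. Math. Phys.} 53 (2012), arXiv:1112.5617.

\bibitem{FSW} R. L. Frank, B. Simon, T. Weidl, Eigenvalue bounds for perturbations of Schr\"odinger operators and Jacobi matrices with regular ground states, \emph{Comm. Math. Phys.} 282 (2008).

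\bibitem{FOT} M. Fukushima, Y. Oshima, M. Takeda, \emph{Dirichlet Forms and Symmetric Markov Processes}, 2nd ed., de Gruyter, 2011.

\bibitem{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{GNY} A. Grigor'yan, Yu. Netrusov, S.-T. Yau, Eigenvalues of elliptic operators and geometric applications, \emph{Surveys in Differential Geometry} IX (2004).

\bibitem{KS} R. Kerman, E. Sawyer, The trace inequality and eigenvalue estimates for Schr\"odinger operators, \emph{Ann. Inst. Fourier} 36 (1986).

\bibitem{Ko} N. Korevaar, Upper bounds for eigenvalues of conformal metrics, \emph{J. Differential Geom.} 37 (1993).

\bibitem{LOT} J. R. Lee, S. Oveis Gharan, L. Trevisan, Multiway spectral partitioning and higher-order Cheeger inequalities, \emph{J. ACM} 61 (2014).

\bibitem{Li} E. H. Lieb, Bounds on the eigenvalues of the Laplace and Schroedinger operators, \emph{Bull. Amer. Math. Soc.} 82 (1976).

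\bibitem{LY} E. H. Lieb, H.-T. Yau, The stability and instability of relativistic matter, \emph{Comm. Math. Phys.} 118 (1988).

\bibitem{Ma} V. Maz'ya, \emph{Sobolev Spaces}, 2nd ed., Springer, 2011.

\bibitem{Ou} E. M. Ouhabaz, \emph{Analysis of Heat Equations on Domains}, Princeton University Press, 2005.

\bibitem{Ro} G. V. Rozenblum, Distribution of the discrete spectrum of singular differential operators, \emph{Soviet Math. (Iz. VUZ)} 20 (1976).

\bibitem{Ro2} G. V. Rozenblum, Domination of semigroups and estimates for eigenvalues, \emph{St. Petersburg Math. J.} 12 (2001).

\end{thebibliography}

\end{document}
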